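\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title{Location of hot spots of conditioned Brownian motion in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The hot spots conjecture for conditioned Brownian motion predicts that the quotient of the first two Dirichlet eigenfunctions of a convex domain is extremal on the boundary. It is disproved in every dimension $d\ge4$ by means of thin convex domains. It is also shown to hold up to a factor independent of the domain and of the dimension, which is a quantitative form of Payne's nodal conjecture.
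\end{abstract}

\maketitle

%---------------------%
\section{Introduction}
%---------------------%

\subsection{Motivation I: the hot spots conjectures}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded convex domain. We denote by $\lambda_1<\lambda_2\le\lambda_3\le\dots$ the eigenvalues of the problem
\begin{equation}
\left\{
\begin{aligned}
 -\Delta u&=\lambda u &&\text{in }\Omega,\\
 u&=0 &&\text{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
and by $u_1,u_2,\dots$ corresponding real orthonormal eigenfunctions, with $u_1>0$. Division by~$u_1$ turns $\Delta+\lambda_1$ into the operator
\[
 L:=u_1^{-2}\dv(u_1^2\,\nabla\,\cdot\,)\qquad\text{in}\qquad L^2(\Omega,u_1^2\,\dd x),
\]
which generates the Brownian motion conditioned to stay in~$\Omega$ forever. Like the Neumann Laplacian, $L$ conserves heat and has a constant first eigenfunction. The hottest and coldest points at large times are therefore governed by its second eigenfunction
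\[
 v:=u_2/u_1 .
\]
This function extends continuously to~$\overline\Omega$ (Lemma~\ref{Lem.gradient}). On a smooth boundary it equals the quotient of the normal derivatives.

For the Neumann Laplacian, Rauch conjectured in 1974 that the second eigenfunction is extremal on the boundary only, see~\cite{BB}. This was verified for various classes of domains \cite{BB,JN,AB,JM}, and by Krej\v{c}i\v{r}\'ik and Tu\v{s}ek~\cite{KT} for thin curved strips on surfaces. A proof for all smooth simply connected planar domains appeared recently in~\cite{OpenAI} and was extended to Lipschitz domains in~\cite{Ban}. There are counterexamples with holes in the plane~\cite{BW}, starlike ones in~$\R^3$~\cite{AB2}, and convex ones in all sufficiently high dimensions, due to de Dios Pont~\cite{dDP}. Steinerberger~\cite{St} showed that Rauch's conjecture cannot fail by more than a universal factor, see also \cite{MPW,dDHT}.

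The corresponding problem for~$L$ was raised by Ba\~nuelos and M\'endez-Hern\'andez~\cite{BM}. We state it for convex domains of any dimension.

\begin{Conjecture}[Hot spots conjecture for conditioned Brownian motion]\label{Conj}
\[
 \forall x\in\Omega,\qquad \min_{\partial\Omega}v<v(x)<\max_{\partial\Omega}v .
\]
\end{Conjecture}

In~\cite{BM} this property is proved for planar domains which are symmetric and convex with respect to both coordinate axes, the nodal line lying on one of the axes. We are aware of no earlier convex counterexample and of no analogue of Steinerberger's inequality. The purpose of this paper is to supply both.

\subsection{Convex domains: location of hot spots}
Our first result is that the conjecture already fails in dimension four.

\begin{theorem}\label{Thm.counter}
For every $d\ge4$ there is a bounded convex domain $\Omega\subset\R^d$ such that $\lambda_2$ is simple and, for a suitable sign of~$u_2$,
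\[
 \max_{\partial\Omega}v<\max_{\overline\Omega}v .
\]
The domain can be chosen smooth and strictly convex, or to be a polytope.
\end{theorem}

Our second result limits the size of the failure. It involves the relative gap
\begin{equation}\label{PPW}
 \eta:=\frac{\lambda_2-\lambda_1}{\lambda_1}\le\frac4d ,
\end{equation}
where the bound is the Payne--P\'olya--Weinberger inequality \cite{PPW,Thompson}.

\begin{theorem}\label{Thm.bound}
There is an absolute constant~$C$ such that, for every $d\ge2$, every bounded convex domain $\Omega\subset\R^d$ and every second eigenfunction~$u_2$,
\begin{equation}\label{universal}
 \max_{\overline\Omega}v\le C\,\max_{\partial\Omega}v .
\end{equation}
Moreover,
\begin{equation}\label{refined}
 \max_{\partial\Omega}v\ge\big(e^{-d\eta/2}-C\,d^{2/3}\eta\big)\max_{\overline\Omega}v .
\end{equation}
\end{theorem}

Neither smoothness of~$\Omega$ nor simplicity of~$\lambda_2$ is assumed, and minima are covered by changing the sign of~$u_2$. By \eqref{PPW} and \eqref{refined}, the best constant in~\eqref{universal} in dimension~$d$ is at most $e^2+O(d^{-1/3})$. In a fixed dimension, the conjecture becomes asymptotically true for thin convex domains of arbitrary shape.

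\begin{corollary}\label{Cor.thin}
There is an absolute constant~$C$ such that, for every convex domain $\Omega\subset\R^d$ of inradius~$\varrho$ and diameter~$D$,
\[
 \max_{\partial\Omega}v\ge\big(1-C\,d\,(\varrho/D)^{2/3}\big)\max_{\overline\Omega}v .
\]
\end{corollary}

The domains that we construct for Theorem~\ref{Thm.counter} have $\varrho/D$ as small as we please. Hence for $d\ge4$ no smallness of $\varrho/D$ gives an exact statement like that of~\cite{KT}. We leave Conjecture~\ref{Conj} open for $d=2,3$, and we make no claim about the Neumann problem.

\subsection{Motivation II: nodal sets}
Payne~\cite{Payne} conjectured that the nodal set of~$u_2$ reaches the boundary. This is false for general domains \cite{HHN,Fournais}. It holds for convex planar domains \cite{Melas,Ale} and for thin curved tubes and layers \cite{FK,KT2}, whose analysis is at the origin of the method of~\cite{KT}. Very recently Sun~\cite{Sun} proved it for convex domains in every dimension.

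Payne's conjecture asks that~$v$ vanish somewhere on~$\partial\Omega$, while Conjecture~\ref{Conj} asks that it take all of its values there. Theorem~\ref{Thm.bound} shows that the boundary values fill at least the range of~$v$ shrunk by a fixed factor. In particular it contains Sun's theorem: $v$ takes both signs on~$\partial\Omega$, hence it vanishes on every slightly shrunken copy of~$\partial\Omega$. The examples of \cite{HHN,Fournais} show that no inequality like~\eqref{universal} holds for general domains, in contrast with the Neumann case.

\subsection{Ideas of the proof}
There are five steps. The first two prove Theorem~\ref{Thm.bound}, and the first together with the last three prove Theorem~\ref{Thm.counter}.
\begin{enumerate}[I.]
\item Quotients of eigenfunctions; \hfill(Section~\ref{Sec.quot})
\item The hot spots inequality; \hfill(Section~\ref{Sec.ineq})
\item Perturbation of barrels; \hfill(Section~\ref{Sec.barrel})
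\item A heat flow with an interior hot spot; \hfill(Section~\ref{Sec.flow})
\item Convergence in thin barrels. \hfill(Section~\ref{Sec.thin})
\end{enumerate}

\subsubsection*{Ad \emph{Step~I}}
The log-concavity of~$u_1$ gives dimension-free Lipschitz bounds on~$v$. They upgrade $L^2$-convergence of eigenfunctions to uniform convergence of quotients, and so take the place of the higher-order elliptic estimates of~\cite{KT}.

\subsubsection*{Ad \emph{Step~II}}
We prove two lower bounds on $\max_{\partial\Omega}v$. The first uses the derivatives of~$v$ as test functions and is effective unless~$\eta$ is small. The second applies the maximum principle to the image of a caloric function under a symmetry of the heat equation, and is effective when~$\eta$ is small. By~\eqref{PPW}, the latter case includes all high dimensions.

\subsubsection*{Ad \emph{Step~III}}
The counterexample is a small perturbation of a \emph{barrel}
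\begin{equation}\label{barrel}
 \Omega=\{(x,y)\in K\times\cC:\ |y|<R(x)\},
\end{equation}
where $K$ is convex, $R$ is concave and $\cC$ is a narrow circular cone. On a barrel, $v$ depends on~$x$ and $r=|y|$ only. We show that a maximum which is interior in these variables becomes interior in~$\Omega$ after a deformation of the lid $\{|y|=R(x)\}$. The same lemma yields a convex planar domain~$K$ for which the quotient of the \emph{third} and the first eigenfunction has an interior maximum.

\subsubsection*{Ad \emph{Step~IV}}
On this~$K$ we design a convex potential~$V$ such that the second eigenfunction~$\psi_2$ of $-\Delta+V$ is orthogonal to the second mode of~$K$ and almost orthogonal to the first. Under the free heat flow the third mode then dominates for a long time. As a result
\begin{equation}\label{flow}
 w(s,x):=e^{(\eps_2-\eps_1)s}\,\frac{(e^{s\Delta}\psi_2)(x)}{(e^{s\Delta}\psi_1)(x)}
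\end{equation}
has its maximum in the interior of a cylinder $[0,S]\times\overline K$. Here $(\eps_i,\psi_i)$ are the eigenpairs of $-\Delta+V$ in~$K$.

\subsubsection*{Ad \emph{Step~V}}
As the cone closes, the lid produces the potential~$V$, the radial variable becomes time, and $v$ converges to~$w$. The idea of a barrel whose radial variable acts as time is due to de Dios Pont~\cite{dDP}, who obtains the required strong radial drift by sending the dimension to infinity. Here the drift comes from the Dirichlet condition on a narrow cone, and a two-dimensional cone suffices.

%-------------------------------------%
\section{Quotients of eigenfunctions}\label{Sec.quot}
%-------------------------------------%

Let $\Omega$ be a bounded convex domain of diameter~$D$. Put
\[
 W:=-2\log u_1,\qquad H:=\nabla^2W,\qquad \dd\mu:=u_1^2\,\dd x,
\]
so that $L=\Delta-\nabla W\cdot\nabla$ and $W\to\infty$ at~$\partial\Omega$. By Brascamp and Lieb~\cite{BL}, $H\ge0$. The eigenvalue equation gives
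\begin{equation}\label{trace}
 \tr H=2\lambda_1+\tfrac12|\nabla W|^2,\qquad
 \int|\nabla W|^2\,\dd\mu=\int\tr H\,\dd\mu=4\lambda_1 .
\end{equation}
We write $e^{s\Delta}$ for the Dirichlet heat semigroup. As $\Omega$ is Lipschitz, its kernel satisfies
\begin{equation}\label{IU}
 c_s\,u_1(x)u_1(y)\le e^{s\Delta}(x,y)\le C_s\,u_1(x)u_1(y)
\end{equation}
with positive constants depending on $s$ and~$\Omega$ \cite{DS}. In particular, every quotient $u_n/u_1$ is bounded. The diffusion generated by~$L$ has the semigroup $P_sf:=e^{\lambda_1s}u_1^{-1}e^{s\Delta}(u_1f)$ and the invariant measure~$\mu$. Since $P_s1=1$, it never reaches~$\partial\Omega$.

\begin{lemma}\label{Lem.BE}
For $s>0$, $x,y\in\Omega$, $g\in C^\infty(\R^d)$ and bounded Borel~$f$,
\begin{align}
 P_s(g^2)-(P_sg)^2&\le2s\,P_s(|\nabla g|^2),\label{local}\\
 |P_sf(x)-P_sf(y)|&\le(2s)^{-1/2}\,\|f\|_\infty\,|x-y|,\label{smoothing}\\
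 (P_sf(x))^2&\le e^{|x-y|^2/(2s)}\,P_s(f^2)(y).\label{Harnack}
\end{align}
\end{lemma}

\begin{proof}
For smooth convex potentials on~$\R^d$ these follow from the local Poincar\'e inequality, its reverse form, and Wang's Harnack inequality \cite[Thms.~4.7.2 and 5.6.1]{BGL}. We reduce to that case.

Given $k>\min W$, mollify $A\dist(\cdot,\{W\le k\})+\min W-2$ with~$A$ large. This gives a smooth convex function~$\Psi$ with $\Psi<W-1$ on $\{W\le k\}$ and $\Psi>W+1$ near $\{W=k+1\}$. Let $W_k$ be a regularised maximum of $W$ and~$\Psi$ on $\{W<k+1\}$, and let $W_k:=\Psi$ elsewhere. Then $W_k$ is smooth and convex on~$\R^d$ and equals~$W$ on $\{W\le k\}$. The diffusions of $W_k$ and~$W$ agree until they leave $\{W<k\}$, and this time tends to infinity almost surely as $k\to\infty$. Hence the semigroups converge pointwise on bounded functions. As $g$ may be taken compactly supported, the inequalities pass to the limit.
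\end{proof}

The last estimate of the next lemma is a gradient comparison of the type introduced by Kr\"oger~\cite{Kroger}, see also~\cite{BQ}. What matters for us is that it does not involve $\min v$.

\begin{lemma}\label{Lem.gradient}
Let $n\ge2$, $v:=u_n/u_1$, $\gamma:=\lambda_n-\lambda_1$ and $M:=\sup v>0$. Then
\begin{align}
 |\nabla v|&\le\sqrt{e\gamma}\,\|v\|_\infty,\label{Lip}\\
 M&\le e^{D\sqrt\gamma}\,\|v_+\|_{L^2(\mu)}\le e^{D\sqrt\gamma},\label{sup}\\
 |\nabla v|&\le\sqrt{2\gamma}\,\Big(M-v+\sqrt{M(M-v)}\Big).\label{onesided}
\end{align}
\end{lemma}

\begin{proof}
We have $P_sv=e^{-\gamma s}v$. Hence \eqref{Lip} is \eqref{smoothing} with $s=1/(2\gamma)$. For~\eqref{sup}, take $f=v_+$ and $s=D/(2\sqrt\gamma)$ in~\eqref{Harnack} and integrate with respect to $\dd\mu(y)$.

Fix $B>M$ and put $\theta:=\log(1+\sqrt{1-v/B})$ and $p:=|\nabla\theta|^2$. Then $\theta$ ranges in a compact subset of $(0,\infty)$, and $p$ is bounded by~\eqref{Lip}. From $v=B(2e^\theta-e^{2\theta})$ and $Lv=-\gamma v$ we get
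\[
 L\theta=-2p-\frac\gamma2-\frac{p-\gamma/2}{e^\theta-1}.
\]
Bochner's formula and $H\ge0$ give, with a constant~$A$,
\[
 \tfrac12Lp\ge\nabla\theta\cdot\nabla L\theta
 \ge\frac{e^\theta}{(e^\theta-1)^2}\,p\Big(p-\frac\gamma2\Big)-A|\nabla p| .
\]
For $\delta>0$ the function $p-\delta W$ has a maximum point $x_\delta\in\Omega$, and $p(x_\delta)\to\sup p$ as $\delta\to0$. At~$x_\delta$ we have $\nabla p=\delta\nabla W$ and, by~\eqref{trace}, $Lp\le\delta LW=2\lambda_1\delta-|\nabla p|^2/(2\delta)$. Therefore
\[
 \frac{e^\theta}{(e^\theta-1)^2}\,p\Big(p-\frac\gamma2\Big)\le(\lambda_1+A^2)\,\delta\qquad\text{at }x_\delta .
\]
It follows that $\sup p\le\gamma/2$, which becomes~\eqref{onesided} as $B\downarrow M$.
\end{proof}

\begin{lemma}\label{Lem.stable}
Let bounded convex domains $\Omega_j$ converge to~$\Omega$ in the Hausdorff distance, and let $\lambda_n(\Omega)$ be simple. Then $\lambda_n(\Omega_j)$ is simple for large~$j$. With suitable signs, the quotients $v_j$ and~$v$ of the $n$th and the first eigenfunction satisfy $v_j(x_j)\to v(x)$ whenever $\overline\Omega_j\ni x_j\to x$.
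\end{lemma}

\begin{proof}
The eigenvalues converge, and the eigenfunctions of simple eigenvalues converge in~$L^2$ \cite[Sec.~2.3]{Henrot}, hence locally uniformly in~$\Omega$. By \eqref{Lip} and~\eqref{sup}, the~$v_j$ are uniformly Lipschitz.
\end{proof}

%----------------------------------%
\section{The hot spots inequality}\label{Sec.ineq}
%----------------------------------%

In this section $\gamma:=\lambda_2-\lambda_1$. We rescale~$u_2$ so that
\[
 \max_{\overline\Omega}v=1,\qquad\text{and put}\qquad b:=\max_{\partial\Omega}v .
\]
Consider the form
\[
 \cE(f,g):=\int(\nabla f\cdot\nabla g-\gamma fg)\,\dd\mu,\qquad \cE[f]:=\cE(f,f),
\]
on $u_1^{-1}W_0^{1,2}(\Omega)$. This space contains all Lipschitz functions. By the variational characterisation of~$\lambda_2$,
\begin{equation}\label{Poincare}
 \cE[f]\ge0\qquad\text{whenever}\qquad\int f\,\dd\mu=0 .
\end{equation}

\subsection{Large relative gap}
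Testing~\eqref{Poincare} with the derivatives of the eigenfunction is an idea of Klartag, see \cite[Sec.~2]{BK}. The next proposition is a quantitative version of Sun's theorem~\cite{Sun}, which also rests on log-concavity and on differentiation relative to the ground state.

\begin{proposition}\label{Prop.large}
We have $\int v_+\,\dd\mu\le(1+4/\eta)\,b$. In particular, $b>0$.
\end{proposition}

\begin{proof}
We may assume $b<1$. The bounded functions $v_i:=\partial_iv$ satisfy
\begin{equation}\label{commute}
 (L+\gamma)v_i=(H\nabla v)_i .
\end{equation}
Let $\chi_k:=\min\{1,(2-W/k)_+\}$. These functions are compactly supported in~$\Omega$, they increase to~$1$, and $\int|\nabla\chi_k|^2\dd\mu\to0$ by~\eqref{trace}. Testing~\eqref{commute} with $\chi_k^2v_i$ gives
\[
 \sum_i\cE[\chi_kv_i]=\int|\nabla\chi_k|^2|\nabla v|^2\,\dd\mu-\int\chi_k^2\,\nabla v\cdot H\nabla v\,\dd\mu .
\]
Hence $\nabla v_i\in L^2(\mu)$, $\chi_kv_i\to v_i$ in the form domain, and
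\[
 \sum_i\cE[v_i]=-\kappa,\qquad\kappa:=\int\nabla v\cdot H\nabla v\,\dd\mu<\infty .
\]
We have $\kappa>0$. Indeed, $\nabla W$ maps $\Omega$ onto~$\R^d$, so $H>0$ on an open set by Sard's theorem, and the analytic function~$v$ is not constant there.

Choose the coordinates so that $\int\nabla v\,\dd\mu=(p,0,\dots,0)$. By~\eqref{Poincare}, $\cE[v_i]\ge0$ for $i\ge2$, so $\cE[v_1]\le-\kappa$. Testing~\eqref{commute} with~$\chi_k$ gives $\gamma p=\int(H\nabla v)_1\,\dd\mu$ in the limit. By the Schwarz inequality and~\eqref{trace},
\begin{equation}\label{mean}
 \gamma^2p^2\le4\lambda_1\kappa .
\end{equation}

Take $t\in(b,1)$ and put $f:=(v-t)_+$ and $a:=\int f\,\dd\mu>0$. The function~$f$ is compactly supported in~$\Omega$, and $Lv=-\gamma v$ yields $\cE[f]=\gamma ta$. The matrix field
\[
 u_1^2H=2\,(\nabla u_1\otimes\nabla u_1-u_1\nabla^2u_1)
\]
has divergence $2(\Delta u_1\nabla u_1-u_1\nabla\Delta u_1)=0$. Therefore
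\[
 \cE(f,v_1)=-\int f\,(H\nabla v)_1\,\dd\mu=-\frac12\int_\Omega\big(u_1^2H\nabla(f^2)\big)_1\,\dd x=0 .
\]
Applying~\eqref{Poincare} to $pf-av_1$ we obtain $a^2\kappa\le p^2\gamma ta$. Thus $t>0$, and $a\le4t/\eta$ by~\eqref{mean}. It remains to use $v_+\le f+t$ and to let $t\downarrow b$.
\end{proof}

\begin{lemma}\label{Lem.diam}
We have $D\sqrt\gamma\le16\,(1+1/\eta)$.
\end{lemma}

\begin{proof}
We may assume $\tau:=6/(D\sqrt\gamma)<1$. Let the first axis be parallel to a diameter with endpoints~$z_\pm$, and let $\int x_1\,\dd\mu=0$. By~\eqref{Poincare}, $\int x_1^2\,\dd\mu\le1/\gamma$. Hence $g:=(1-\sqrt\gamma\,|x_1|/3)_+$ satisfies $\|g\|_{L^2(\mu)}\ge2/3$ and $|\nabla g|^2\le\gamma/9$. The test function $gu_1$ shows that $\Omega':=\Omega\cap\{|x_1|<3/\sqrt\gamma\}$ has first eigenvalue at most $\lambda_1+\gamma/4$. The two sets $(1-\tau)\Omega'+\tau z_\pm$ are disjoint and lie in~$\Omega$. Consequently $(1-\tau)^2(\lambda_1+\gamma)\le\lambda_1+\gamma/4$, which gives $\tau\ge3\eta/(8+8\eta)$.
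\end{proof}

Since $v\le1$, estimate~\eqref{sup} gives $\int v_+\dd\mu\ge\int v_+^2\,\dd\mu\ge e^{-2D\sqrt\gamma}$. Altogether,
\begin{equation}\label{large}
 b\ge\frac{\eta}{\eta+4}\,e^{-32(1+1/\eta)} .
\end{equation}

\subsection{Small relative gap}

\begin{proposition}\label{Prop.small}
For every $S>d/(2\lambda_1)$,
\[
 b\ge e^{-\gamma S}-\frac{\sqrt5\,\gamma S\,e^{3\gamma S}}{\sqrt{2\lambda_1S-d}} .
\]
\end{proposition}

\begin{proof}
We may assume $be^{\gamma S}<1$. Then $v$ attains its maximum at an interior point, which we take as the origin. Fix $c\in(be^{\gamma S},1)$ and consider the caloric function
\[
 f(s,x):=c\,e^{\lambda_1(S-s)}u_1-e^{\lambda_2(S-s)}u_2
 =e^{\lambda_1(S-s)}\,u_1\,\big(c-e^{\gamma(S-s)}v\big),\qquad0\le s\le S .
\]
The operators $x_i+2s\partial_i$ commute with $\partial_s-\Delta$. Applying the sum of their squares, we see that
\[
 F:=|x|^2f+4s\,x\cdot\nabla f+2ds\,f+4s^2\Delta f
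\]
is caloric too. The factor $c-e^{\gamma(S-s)}v$ is Lipschitz and positive near~$\partial\Omega$. By log-concavity,
\[
 x\cdot\nabla u_1(x)\le u_1(x)\log\frac{u_1(x)}{u_1(0)}\le0\qquad\text{near }\partial\Omega .
\]
As $f$ and $\Delta f$ vanish on~$\partial\Omega$, we conclude that $\limsup F\le0$ at~$\partial\Omega$, uniformly in~$s$. The maximum principle gives $F(S,0)\le(e^{S\Delta}F(0,\cdot))(0)$. After division by $u_1(0)=u_2(0)$, this reads
\[
 2dS(c-1)+4S^2(\lambda_2-c\lambda_1)\le P_S\big[|x|^2(c-e^{\gamma S}v)\big](0).
\]
Put $\sigma^2:=P_S(|x|^2)(0)>0$, and let $\Cov$ denote the covariance under the probability measure $P_S(0,\cdot)$. Since $P_Sv(0)=e^{-\gamma S}$ and $\lambda_2>\lambda_1$, we arrive at
\begin{equation}\label{cov}
 (1-c)\big(2S(2\lambda_1S-d)+\sigma^2\big)\le-e^{\gamma S}\Cov(|x|^2,v).
\end{equation}

By~\eqref{local}, the variance of~$|x|^2$ is at most $8S\sigma^2$. To bound that of~$v$, put $g:=1-v\ge0$. By~\eqref{onesided},
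\[
 L(g^2)=2|\nabla v|^2+2\gamma g(1-g)\le\gamma\,(6g^2+10g).
\]
All these functions are bounded, $g(0)=0$, and $P_sg(0)=1-e^{-\gamma s}\le\gamma s$. Dynkin's formula and Gronwall's lemma give $P_S(g^2)(0)\le5(\gamma S)^2e^{6\gamma S}$. So the right-hand side of~\eqref{cov} is at most $\sqrt{8S}\,\sigma\sqrt5\,\gamma S\,e^{4\gamma S}$. By the inequality of arithmetic and geometric means, the left-hand side is at least $(1-c)\sqrt{8S}\,\sigma\sqrt{2\lambda_1S-d}$. The claim follows as $c\downarrow be^{\gamma S}$.
\end{proof}

\subsection*{Proof of Theorem~\ref{Thm.bound}}
Choose $S$ by $2\lambda_1S=d+d^{2/3}$. Then $\gamma S=\frac12(d+d^{2/3})\eta\le d\eta\le4$, and Proposition~\ref{Prop.small} gives~\eqref{refined} with the constant $C_1:=\frac12+\sqrt5\,e^{12}$. By~\eqref{PPW} it follows that $b\ge e^{-2}-4^{2/3}C_1\eta^{1/3}$. Hence $b\ge e^{-2}/2$ if $\eta\le\eta_0$, where $\eta_0>0$ is absolute. For $\eta\ge\eta_0$, an absolute lower bound is provided by~\eqref{large}.\hfill\qed

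\subsection*{Proof of Corollary~\ref{Cor.thin}}
Since $\eta\le2$, Lemma~\ref{Lem.diam} gives $\eta^3\le48^2/(\lambda_1D^2)$. Convex domains satisfy $\lambda_1\ge\pi^2/(4\varrho^2)$ \cite{Protter}. Now apply~\eqref{refined}.\hfill\qed

%---------------------------------%
\section{Perturbation of barrels}\label{Sec.barrel}
%---------------------------------%

Let $K\subset\R^k$ be a bounded convex domain, and let $R$ be smooth and positive on~$\overline K$ with negative definite Hessian. We allow $k=0$, in which case $K$ is a point and $R$ a constant. Let $m\ge2$, let $\Sigma\subset\mathbb S^{m-1}$ be an open cap smaller than a hemisphere (an arc if $m=2$), and let $\cC:=\{r\theta:r>0,\ \theta\in\Sigma\}$. The barrel $\Omega\subset\R^{k+m}$ defined by~\eqref{barrel} is convex. We call
\[
 G:=\{(x,r):x\in K,\ 0<r<R(x)\}
\]
its \emph{profile}, and $\{(x,R(x)):x\in K\}$ the \emph{lid}.

Let $\sigma_1<\sigma_2\le\dots$ be the Dirichlet eigenvalues of~$\Sigma$, with orthonormal eigenfunctions~$Y_j$ and $Y_1>0$. The substitution $u=r^{-(m-1)/2}U(x,r)Y_j(\theta)$ decomposes the Dirichlet Laplacian of~$\Omega$ into the operators
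\[
 A_j:=-\Delta_x-\partial_r^2+\frac{\nu_j^2-1/4}{r^2},\qquad
 \nu_j:=\sqrt{\sigma_j+(m-2)^2/4}>1,
\]
with form domain $W_0^{1,2}(G)$. Eigenvalues below the spectrum of~$A_2$ belong to~$A_1$. The quotients of their eigenfunctions do not depend on~$\theta$, and we regard them as functions on~$\overline G$. Their maxima are thus attained on~$\partial\Omega$ as well. The next lemma removes this degeneracy.

\begin{lemma}\label{Lem.lift}
Let $n\ge2$, and let the eigenvalues $\lambda_1,\dots,\lambda_n$ of the barrel be simple and lie below the spectrum of~$A_2$. Suppose that $v:=u_n/u_1$ is negative at a point of the lid and that
\[
 \max_{\partial G}v<\max_{\overline G}v .
\]
Then there are convex domains $\Omega_\delta\subset K\times\cC$, defined for small~$\delta$ of one sign and converging to~$\Omega$ as $\delta\to0$, and a compact set $N\subset G$ with the following properties.
\begin{enumerate}[\rm(i)]
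\item The quotient $v_\delta$ of the $n$th and the first eigenfunction of~$\Omega_\delta$ attains its maximum over~$\overline\Omega_\delta$ only in $N\times\Sigma\subset\Omega_\delta$.
\item For $i\le n$, the quotient of the $i$th and the first eigenfunction of~$\Omega_\delta$ converges to $u_i/u_1$ in $C^1(N\times\overline\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $t$ with $\max\{0,\max_{\partial G}v\}<t<\max_{\overline G}v$ and put $N:=\{v\ge t\}$.

\emph{The deformation.}
We may assume that one of the basis functions, $Y_J$, is the second rotationally symmetric eigenfunction of~$\Sigma$ (the second even one if $m=2$). Then $g:=Y_J/Y_1$ is smooth on~$\overline\Sigma$, non-constant, and constant on~$\partial\Sigma$. Extend it smoothly to the sphere. Choose $0\le\zeta\in C_0^\infty(K\times(0,\infty))$ which is positive at the given point of the lid and whose support meets~$\overline G$ only where $v<0$. Put
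\[
 X(x,y):=\big(0,\ \zeta(x,|y|)\,g(y/|y|)\,y\big),\qquad
 \Phi_\delta:=\mathrm{id}+\delta X,\qquad\Omega_\delta:=\Phi_\delta(\Omega).
\]
For small~$|\delta|$ the map $\Phi_\delta$ is a diffeomorphism which preserves $K\times\cC$. The function $\Xi(x,y):=|y|^2/R(x)-R(x)$ has a positive definite Hessian, because its first term is convex and strongly so in~$y$, while the second is strongly convex in~$x$. As $X$ has compact support, $\Xi\circ\Phi_\delta^{-1}$ is convex for small~$|\delta|$. So $\Omega_\delta=(K\times\cC)\cap\{\Xi\circ\Phi_\delta^{-1}<0\}$ is convex \emph{for both signs of}~$\delta$.

\emph{The first variation.}
For $i\le n$, the eigenvalue $\lambda_i(\Omega_\delta)$ and the pulled-back eigenfunction $u_{i,\delta}\circ\Phi_\delta\in W_0^{1,2}(\Omega)$ depend smoothly on~$\delta$, by perturbation theory for simple eigenvalues \cite[Chap.~VII]{Kato}. The derivative $\dot u_i:=\partial_\delta u_{i,\delta}|_{\delta=0}$ satisfies
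\[
 (\Delta+\lambda_i)\dot u_i=-\dot\lambda_iu_i,\qquad\dot u_i+X\cdot\nabla u_i\in W_0^{1,2}(\Omega).
\]
Write $u_i=r^{-(m-1)/2}U_iY_1$. Then $X\cdot\nabla u_i=\zeta\,r\partial_r(r^{-(m-1)/2}U_i)\,Y_J$ is smooth up to the boundary and contains the mode~$Y_J$ only. For $j\ge2$ the operator $A_j-\lambda_i$ is strictly positive. Hence the components of~$\dot u_i$ with $j\notin\{1,J\}$ vanish, and its $J$th component~$Z_i$ is the weak solution of
\[
 (A_J-\lambda_i)Z_i=0\quad\text{in }G,\qquad Z_i=-\zeta\,r\,\partial_rU_i\quad\text{on }\partial G .
\]
On the lid, $\partial_rU_1<0$ by Hopf's lemma and $\partial_rU_n=v\,\partial_rU_1$. Since $A_J-\lambda_i$ obeys the maximum principle, $Z_1>0$ and $Z_n\le0$ in~$G$.

Near $N\times\overline\Sigma$ the map $\Phi_\delta$ is the identity, the boundary is smooth, and $u_1$ has a non-zero normal derivative. By elliptic regularity up to the boundary, the quotients of eigenfunctions depend smoothly on~$\delta$ in $C^1(N\times\overline\Sigma)$. This proves~(ii). It also shows that, uniformly on $N\times\overline\Sigma$,
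\[
 v_\delta=v+\delta\big(a_0(x,r)+a(x,r)\,g(\theta)\big)+O(\delta^2),\qquad
 a:=\frac{Z_n-vZ_1}{U_1}<0,
\]
where $a_0$ comes from the mode~$Y_1$.

\emph{The maximum.}
Pick $\theta_0\in\Sigma$ with $g(\theta_0)\ne g|_{\partial\Sigma}$, and fix the sign of~$\delta$ by requiring $\delta\,(g(\theta_0)-g|_{\partial\Sigma})<0$. For small such~$\delta$,
\[
 v_\delta(x,r\theta_0)>v_\delta(x,r\theta)\qquad\text{for all }(x,r)\in N,\ \theta\in\partial\Sigma .
\]
By Lemma~\ref{Lem.stable}, $v_\delta\circ\Phi_\delta\to v$ uniformly on~$\overline\Omega$. Hence all maximum points of~$v_\delta$ lie in $N\times\overline\Sigma$ for small~$\delta$, and (i) follows.
\end{proof}

The first application provides the cross-section of our counterexample.

\begin{proposition}\label{Prop.K}
There is a bounded convex domain $K\subset\R^2$ whose Dirichlet eigenvalues~$E_j$, orthonormal eigenfunctions~$e_j$ and quotients $q_j:=e_j/e_1$ satisfy:
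\begin{enumerate}[\rm(a)]
\item $E_1<E_2<E_3<E_4$;
\item $\max_{\partial K}q_3<\max_{\overline K}q_3$;
\item $\nabla q_2(x_0)$ and $\nabla q_3(x_0)$ are linearly independent at some $x_0\in K$.
\end{enumerate}
\end{proposition}

\begin{proof}
The positive zeros of the Bessel function~$J_\nu$ obey
\begin{equation}\label{zeros}
 z_{\nu,l}=\nu+c_l\,\nu^{1/3}+o(\nu^{1/3})\quad\text{as }\nu\to\infty,\qquad0<c_1<c_2<\dots,
\end{equation}
see \cite[Sec.~10.21]{DLMF}. Fix a large~$\nu$ with $z_{\nu,3}<z_{2\nu,1}$. The sector of radius~$1$ and angle $\pi/\nu$ is a barrel with $k=0$, $m=2$ and $\nu_j=j\nu$. Its first three eigenvalues are simple and lie below the spectrum of~$A_2$. Up to a positive factor, its third quotient can be taken as $-J_\nu(z_{\nu,3}r)/J_\nu(z_{\nu,1}r)$. This function is negative at $r=0$ and $r=1$, and positive somewhere in between. So Lemma~\ref{Lem.lift} applies with $n=3$, and $K:=\Omega_\delta$ satisfies (a) and~(b) for small~$\delta$.

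On the sector, the Wronskian $U_1^2\,(U_2/U_1)'$ vanishes at $r=0$ and $r=1$, and its derivative $(\lambda_1-\lambda_2)U_1U_2$ changes sign exactly once. Hence $(U_2/U_1)'\ne0$ on $(0,1)$. By Lemma~\ref{Lem.lift}, for small~$\delta$ we have $\partial_rq_2\ne0$ on the compact set of maximum points of~$q_3$. Take a point of this set with the largest polar angle. The level curve of~$q_2$ through it is locally a graph over the angle. If (c) failed, $q_3$ would be constant on this curve, contrary to the choice of the point.
\end{proof}

%-----------------------------------------------%
\section{A heat flow with an interior hot spot}\label{Sec.flow}
%-----------------------------------------------%

From now on $K$ is the domain of Proposition~\ref{Prop.K}, $\gamma_j:=E_j-E_1$, and $e^{s\Delta}$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(K)$. For a potential~$V$, let $\eps_1<\eps_2\le\dots$ be the Dirichlet eigenvalues of $-\Delta+V$ in~$K$, let $\psi_1>0,\psi_2,\dots$ be orthonormal eigenfunctions, and define~$w$ by~\eqref{flow}. We have
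\begin{equation}\label{series}
 w(s,x)=e^{\Gamma s}\,\frac{\sum_j\langle\psi_2,e_j\rangle\,e^{-\gamma_js}q_j(x)}{\sum_j\langle\psi_1,e_j\rangle\,e^{-\gamma_js}q_j(x)},\qquad\Gamma:=\eps_2-\eps_1 .
\end{equation}
For $s>0$ both series converge uniformly by~\eqref{sup}, and the denominator is bounded away from zero by~\eqref{IU}. So $w$ is continuous on $(0,\infty)\times\overline K$.

\begin{lemma}\label{Lem.V}
There are constants $c,C>0$ such that, for every small $\tau>0$, there is a potential $V\in C^\infty(\R^2)$ with $\nabla^2V>0$ for which $\eps_2$ is simple and
\begin{gather*}
 \langle\psi_2,e_1\rangle=-\tau,\qquad\langle\psi_2,e_2\rangle=0,\qquad\langle\psi_2,e_3\rangle\ge c,\\
 \langle\psi_1,e_1\rangle\ge c,\qquad|\psi_2|\le C\psi_1,\qquad\gamma_3+1\le\Gamma\le C .
\end{gather*}
\end{lemma}

\begin{proof}
\emph{A family of oscillators.}
Fix $\zeta\in C_0^\infty((1,2))$ with $\int\zeta=1$ and put
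\[
 \varphi_\beta(t):=te^{-t^2/2}+\beta\zeta(t),\qquad Q_\beta:=3+\varphi_\beta''/\varphi_\beta .
\]
Then $Q_\beta(t)=t^2$ outside $(1,2)$, and $Q_\beta(t)-t^2\to0$ in~$C^2$ as $\beta\to0$. For $|\beta|\le\beta_0$ with $\beta_0$ small, $Q_\beta''\ge1$ and $\varphi_\beta$ has exactly one zero. Thus $\varphi_\beta$ is the second eigenfunction of $-\partial_t^2+Q_\beta$, with eigenvalue~$3$. For a unit vector $\omega\in\R^2$ let
\[
 Q(\xi):=Q_\beta(\xi\cdot\omega)+4(\xi\cdot\omega^\perp)^2 .
\]
If $\beta_0$ is small, the first three eigenvalues of $-\Delta+Q$ in~$\R^2$ are within $1/2$ of $3,5,7$. The normalised second eigenfunction~$\Psi$ can be taken as a positive multiple of $\varphi_\beta(\xi\cdot\omega)\,e^{-(\xi\cdot\omega^\perp)^2}$. Hence
\begin{equation}\label{moments}
 \int\Psi\,\dd\xi=m_0(\beta)\,\beta,\qquad\int\xi\,\Psi\,\dd\xi=m_1(\beta)\,\omega,
\end{equation}
with positive continuous functions $m_0,m_1$.

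\emph{Concentration at~$x_0$.}
Put $V(x):=h^{-2}Q((x-x_0)/h)$. After rescaling, $-\Delta+V$ becomes $h^{-2}(-\Delta+Q)$ on the domain $(K-x_0)/h$, which increases to~$\R^2$ as $h\downarrow0$. Since $Q\ge|\xi|^2-\mathrm{const}$, the min-max principle and compactness show that $h^2\eps_i$ converges to the $i$th eigenvalue in~$\R^2$, and that $\Psi_h(\xi):=h\psi_2(x_0+h\xi)$ converges to~$\Psi$ in~$L^2$. Both convergences are uniform in $(\beta,\omega)$. Here the sign is fixed by $\int\Psi_h\Psi>0$, which makes $\psi_2$ continuous in $(\beta,\omega)$.

Testing the eigenvalue equation with $e^{2|\xi|}\Psi_h$ gives $\int(Q-h^2\eps_2-1)\,e^{2|\xi|}\Psi_h^2\le0$. So $e^{|\xi|}\Psi_h$ is bounded in~$L^2$, and $(1+|\xi|)(\Psi_h-\Psi)\to0$ in~$L^1$. The functions $f_j:=e_j-q_j(x_0)e_1$ vanish at~$x_0$ and have gradient $e_1(x_0)\nabla q_j(x_0)$ there. By~\eqref{moments}, uniformly in $(\beta,\omega)$,
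\begin{equation}\label{limits}
\begin{aligned}
 h^{-1}\langle\psi_2,e_1\rangle&\to m_0(\beta)\,e_1(x_0)\,\beta,\\
 h^{-2}\langle\psi_2,f_j\rangle&\to m_1(\beta)\,e_1(x_0)\,\omega\cdot\nabla q_j(x_0),\qquad j=2,3 .
\end{aligned}
\end{equation}

\emph{Choice of the parameters.}
By Proposition~\ref{Prop.K}(c) there is a closed arc~$I$ of directions on which $\omega\cdot\nabla q_3(x_0)>0$ and at whose endpoints $\omega\cdot\nabla q_2(x_0)$ has opposite signs. Consider the rectangle $[-\beta_0,\beta_0]\times I$. By~\eqref{limits} we can fix~$h$ so small that:
\begin{itemize}
\item $\eps_2$ is simple, $\Gamma\ge\gamma_3+1$ and $\langle\psi_2,f_3\rangle>0$ on the whole rectangle;
\item $\langle\psi_2,e_1\rangle$ has strict and opposite signs on the sides $\beta=\pm\beta_0$;
\item $\langle\psi_2,f_2\rangle$ has strict and opposite signs on the other two sides.
\end{itemize}
By the Poincar\'e--Miranda theorem, for every small~$\tau$ there is a point of the rectangle with $\langle\psi_2,e_1\rangle=-\tau$ and $\langle\psi_2,f_2\rangle=q_2(x_0)\tau$. This gives the first line of the claim.

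By compactness of the rectangle, $\langle\psi_1,e_1\rangle$ is bounded below, while $|\eps_1|$, $|\eps_2|$ and $\|V\|_{L^\infty(K)}$ are bounded above. The kernel of $e^{\Delta-V}$ is therefore uniformly comparable with that of~$e^\Delta$. Then~\eqref{IU} gives $|\psi_2|\le C'e_1\le C\psi_1$.
\end{proof}

\begin{proposition}\label{Prop.flow}
There are $V\in C^\infty(\R^2)$ with $\nabla^2V>0$ and $V\ge0$ on~$K$, a time $S>0$ and a point $(s_*,x_*)\in(0,S)\times K$ such that $\eps_2$ is simple and
\[
 w(s_*,x_*)>w_\partial:=\sup\big\{w(s,x):(s,x)\in(\{0,S\}\times K)\cup((0,S]\times\partial K)\big\}.
\]
\end{proposition}

\begin{proof}
Take the potentials of Lemma~\ref{Lem.V} along a sequence $\tau\to0$ for which $\Gamma\to\Gamma_0\ge\gamma_3+1$. Adding a constant to~$V$ does not change~$w$, so we may assume $V\ge0$ on~$K$. Write $a_1:=\langle\psi_1,e_1\rangle$ and $a_3:=\langle\psi_2,e_3\rangle$; both lie in $[c,1]$. By~\eqref{series}, uniformly in $\tau$ and $x\in\overline K$,
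\[
 w(s,x)=e^{\Gamma s}\,\frac{-\tau+a_3e^{-\gamma_3s}q_3(x)+O(e^{-\gamma_4s})}{a_1+O(e^{-\gamma_2s})}\qquad\text{as }s\to\infty .
\]
Together with $|w|\le Ce^{\Gamma s}$, this also gives $|w|\le C'e^{\Gamma s}(\tau+e^{-\gamma_3s})$ for all $s\ge0$. Define $s_\tau\to\infty$ by $a_3e^{-\gamma_3s_\tau}=\tau$. Then
\[
 \frac{a_1}{\tau e^{\Gamma s_\tau}}\,w(s_\tau+t,x)\longrightarrow
 F(t,x):=e^{(\Gamma_0-\gamma_3)t}\,q_3(x)-e^{\Gamma_0t}
\]
uniformly for bounded~$t$. For $-s_\tau\le t\le0$ both sides are $O(e^t)$. Hence their difference tends to zero uniformly on $-s_\tau\le t\le t_1$, for any fixed~$t_1$.

Choose $t_1$ with $F(t_1,\cdot)<0$. Since $\max q_3>0$, the function~$F$ has a positive maximum on $(-\infty,t_1]\times\overline K$. By Proposition~\ref{Prop.K}(b), it is attained only in $(-\infty,t_1)\times K$. As $F\to0$ for $t\to-\infty$, the supremum of~$F$ on $(-\infty,t_1]\times\partial K$ is strictly smaller. The claim follows with $S:=s_\tau+t_1$ and $\tau$ small.
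\end{proof}

%-------------------------------------%
\section{Convergence in thin barrels}\label{Sec.thin}
%-------------------------------------%

Fix $d\ge4$, put $m:=d-2$, and fix $V$ and~$S$ from Proposition~\ref{Prop.flow}. We let the radius of the cap $\Sigma\subset\mathbb S^{m-1}$ tend to zero. Then $\nu:=\nu_1\to\infty$. The ratio $\nu_2^2/\nu^2$ tends to that of the first two Dirichlet eigenvalues of a ball in~$\R^{m-1}$, which exceeds~$1$. Write $z_l:=z_{\nu,l}$ and consider the barrel~\eqref{barrel} with
\[
 \Lambda:=\frac{\nu}{2S},\qquad R_0:=\frac{z_1}{\sqrt\Lambda},\qquad
 R(x):=R_0\,\rho(x),\qquad\rho:=1-\frac{V}{2\Lambda}.
\]
For large~$\nu$ this is admissible, and $R_0^2\sim2S\nu$ and $0\le R_0-R=O(\nu^{-1/2})$. Below, $C$ denotes constants independent of~$\nu$.

\subsection{$L^2$-convergence}
The Dirichlet operator $B:=-\partial_r^2+(\nu^2-\frac14)r^{-2}$ on $(0,R_0)$ has the eigenvalues $z_l^2/R_0^2$. The lowest one is~$\Lambda$, and its normalised eigenfunction $\chi>0$ is a multiple of $\sqrt r\,J_\nu(\sqrt\Lambda\,r)$. By~\eqref{zeros}, the gap of~$B$ is of order $\nu^{1/3}$. The form $\mathfrak b\ge0$ of $B-\Lambda$ satisfies
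\begin{equation}\label{radial}
\begin{aligned}
 \|f'\|^2+\Big(\nu^2-\frac14\Big)\int_0^{R_0}\Big(\frac1{r^2}-\frac1{R_0^2}\Big)f^2\,\dd r
 &=\mathfrak b[f]+\frac{z_1^2-\nu^2+\frac14}{R_0^2}\,\|f\|^2\\
 &\le\mathfrak b[f]+C\nu^{1/3}\|f\|^2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{Lem.L2}
For large~$\nu$ the eigenvalues $\lambda_1,\lambda_2$ of the barrel are simple and lie below the spectrum of~$A_2$. Let $U_1,U_2$ be the corresponding normalised eigenfunctions of~$A_1$, extended by zero. With suitable signs,
\[
 \lambda_i-\Lambda\to\eps_i,\qquad\|U_i-\psi_i\otimes\chi\|_{L^2(K\times(0,R_0))}\to0,\qquad i=1,2 .
\]
\end{lemma}

\begin{proof}
The substitution $U(x,r)=\rho(x)^{-1/2}f(x,r/\rho(x))$ is a unitary map from $L^2(K\times(0,R_0))$ onto $L^2(G)$. With $T:=r\partial_r+\frac12$, it turns the form of $A_1-\Lambda+1$ into
\[
 \|\nabla_xf-(\nabla\log\rho)\,Tf\|^2+\int_K\rho^{-2}\,\mathfrak b[f(x,\cdot)]\,\dd x+\iint\big(\Lambda(\rho^{-2}-1)+1\big)f^2 .
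\]
Here $\Lambda(\rho^{-2}-1)\to V$ uniformly, and $|\log\rho|+|\nabla\log\rho|\le C/\nu$. By~\eqref{radial},
\begin{equation}\label{dilation}
 \nu^{-2}\|Tf\|^2\le C\nu^{-2/3}\Big(\int_K\mathfrak b[f(x,\cdot)]\,\dd x+\|f\|^2\Big).
\end{equation}
Hence our form equals $1+o(1)$ times the form of the decoupled operator $(-\Delta_x+V)+(B-\Lambda)+1$, uniformly in~$f$. The inverses of the two operators thus differ by $o(1)$ in norm.

For large~$\nu$ the three lowest eigenvalues of the decoupled operator are $\eps_1+1<\eps_2+1<\eps_3+1$, with eigenfunctions $\psi_i\otimes\chi$. This gives the convergence of the eigenvalues of $A_1-\Lambda$ and of the transformed eigenfunctions. Since $T$ generates the dilations, \eqref{dilation} shows that the substitution moves $\psi_i\otimes\chi$ by $O(\nu^{-1/3})$ in~$L^2$. Finally, $A_2\ge(\nu_2^2-\frac14)/R_0^2\ge(1+c)\Lambda$ for some $c>0$ and all large~$\nu$.
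\end{proof}

\subsection{The radial variable as time}
For $0\le r<R_0$ define the increasing functions
\[
 t_l(r):=\frac{r^2}{z_l^2-\Lambda r^2},\qquad t(r):=\sum_{l=1}^\infty t_l(r).
\]

\begin{lemma}\label{Lem.slices}
There are radii $r_\nu<\min_{\overline K}R$ with $R_0-r_\nu\to0$ and $t(r_\nu)\to S$ which have the following property. If $0<r_\nu'\le r_\nu$ and $t(r_\nu)-t(r_\nu')\to s$ along a sequence $\nu\to\infty$, then
\[
 \frac{U_i(\cdot,r_\nu')}{\chi(r_\nu')}\to e^{\eps_is}e^{s\Delta}\psi_i\qquad\text{in }L^2(K),\quad i=1,2 .
\]
\end{lemma}

\begin{proof}
The product formula $J_\nu(y)=\mathrm{const}\cdot y^\nu\prod_l(1-y^2/z_l^2)$ \cite[Sec.~10.21]{DLMF} gives $r\chi'/\chi=\nu+\frac12-2\Lambda t$. From~\eqref{radial} with $f=\chi$, and from Hardy's inequality for the last bound, we obtain
\[
 \int(t-S)^2\chi^2\,\dd r\le C\nu^{-2/3},\qquad
 \int(R_0-r)\chi^2\,\dd r\le C\nu^{-1/6},\qquad
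 \int\frac{\chi^2\,\dd r}{\nu(R_0-r)^2}\le C\nu^{-2/3}.
\]
By Lemma~\ref{Lem.L2}, also $\int\|U_i(\cdot,r)/\chi(r)-\psi_i\|_{L^2(K)}^2\,\chi^2\,\dd r\to0$. Since $\chi^2\dd r$ is a probability measure, there are radii~$r_\nu$ with
\begin{equation}\label{good}
 t(r_\nu)\to S,\qquad R_0-r_\nu\to0,\qquad\sqrt\nu\,(R_0-r_\nu)\to\infty,\qquad
 \frac{U_i(\cdot,r_\nu)}{\chi(r_\nu)}\to\psi_i\ \text{ in }L^2(K).
\end{equation}
In particular $r_\nu<\min R$ for large~$\nu$, and
\begin{equation}\label{tl}
 \max_l\,\max_{r\le r_\nu}t_l(r)=t_1(r_\nu)\le\frac{R_0}{\Lambda(R_0-r_\nu)}\to0 .
\end{equation}

For $r<\min R$ the variables separate. The coefficient $\langle U_i(\cdot,r),e_j\rangle$ solves the differential equation $Bf=(\Lambda+p)f$ with
\[
 p:=\lambda_i-\Lambda-E_j\to\eps_i-E_j ,
\]
and it is square integrable at $r=0$. It is thus a multiple of $r^{\nu+1/2}\prod_l(1-(\Lambda+p)r^2/z_l^2)$, that is, of $\chi(r)\prod_l(1-p\,t_l(r))$. Consequently
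\[
 \frac{\langle U_i(\cdot,r_\nu'),e_j\rangle}{\chi(r_\nu')}
 =\frac{\langle U_i(\cdot,r_\nu),e_j\rangle}{\chi(r_\nu)}\;\prod_{l=1}^\infty\frac{1-p\,t_l(r_\nu')}{1-p\,t_l(r_\nu)} .
\]
For each~$j$ the product tends to $e^{(\eps_i-E_j)s}$, by~\eqref{tl} and the boundedness of $t(r_\nu)$. For all~$j$ beyond an index independent of~$\nu$ we have $p\le0$, and then the product lies in $(0,1]$. The claim now follows from the last limit in~\eqref{good}.
\end{proof}

\subsection{Uniform convergence}
Let $v_\nu:=U_2/U_1$, a continuous function on~$\overline G$.

\begin{proposition}\label{Prop.conv}
The functions $v_\nu$ are bounded and Lipschitz uniformly in large~$\nu$. In the situation of Lemma~\ref{Lem.slices}, $v_\nu(\cdot,r_\nu')\to w(s,\cdot)$ uniformly on~$K$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem.slices} the convergence holds in measure, so it suffices to prove the first statement. Put $M_\nu:=\max|v_\nu|$. Since $\lambda_2-\lambda_1$ is bounded, \eqref{Lip} shows that $v_\nu/M_\nu$ is uniformly Lipschitz. As $R_0-r_\nu\to0$, there are $r_\nu'\in(0,r_\nu]$ with $\sup_K|v_\nu(\cdot,r_\nu')|\ge M_\nu/2$. Suppose that $M_\nu\to\infty$ along a sequence; we may assume that $t(r_\nu')$ converges. Then $v_\nu(\cdot,r_\nu')/M_\nu$ tends to zero in measure, hence uniformly. This is a contradiction.
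\end{proof}

\subsection*{Proof of Theorem~\ref{Thm.counter}}
The function~$t$ is continuous and $t(0)=0$, so we can choose $r_\nu'$ with $t(r_\nu)-t(r_\nu')\to s_*$. Proposition~\ref{Prop.conv} gives
\[
 \liminf_{\nu\to\infty}\,\max_{\overline G}v_\nu\ge w(s_*,x_*).
\]
Now take any sequence of points of~$\partial G$. After passing to a subsequence, they all lie on the lid, or all on $\{r=0\}$, or all above~$\partial K$. By the uniform Lipschitz bound we may move their radial coordinates into $(0,r_\nu]$ at the cost of $o(1)$. Along a further subsequence, Proposition~\ref{Prop.conv} then applies with $s=0$ in the first case, $s=S$ in the second, and some $s\in[0,S]$ in the third. Therefore
\[
 \limsup_{\nu\to\infty}\,\max_{\partial G}v_\nu\le w_\partial<w(s_*,x_*).
\]
In the same way $v_\nu(x,R(x))\to\psi_2(x)/\psi_1(x)$ for $x\in K$, and this limit is negative somewhere.

Together with Lemma~\ref{Lem.L2}, this verifies all hypotheses of Lemma~\ref{Lem.lift} with $n=2$, provided that $\nu$ is large. We obtain a convex domain $\Omega_\delta\subset\R^d$ whose second eigenvalue is simple and whose quotient~$v$ attains its maximum at interior points only. By Lemma~\ref{Lem.stable}, the same holds for all convex domains sufficiently close to~$\Omega_\delta$ in the Hausdorff distance. These include smooth strictly convex domains and polytopes.\hfill\qed

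\begin{remark}
The inradius of these domains is at most that of~$K$, while their diameter is of order~$\sqrt\nu$. This justifies the comment after Corollary~\ref{Cor.thin}. The construction uses two dimensions for the cone and two for~$K$. Property~(c) of Proposition~\ref{Prop.K} has no analogue on an interval, so the case $d=3$ would need a different argument.
\end{remark}

\end{document}
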